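\documentclass[a4paper,11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}

\def\Z{{\mathbb{Z}}}
\def\Q{{\mathbb{Q}}}
\def\C{{\mathbb{C}}}
\def\M{\overline{\mathcal{M}}}

\begin{document}

\title{Extremal classes, quantum products and Chern numbers of symplectic Fano manifolds of dimension six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract:}

Fine and Panov asked whether every symplectic Fano manifold of dimension six is diffeomorphic to a Fano threefold. We study this question without any group action, for manifolds of minimal Chern number $N \geq 2$ whose point class has non-zero quantum square. We show that the classes of Chern number two or three which deform the product with $H^2$ have the numerical shape of Mori's extremal rays, and deduce Mukai's inequality $b_2(N-1) \leq 3$. Unless $N=2$ and $b_2=1$, we then prove, by means of invariants of genus one and two, that the manifold is simply connected and has the rational cohomology ring and Chern classes of one of five Fano threefolds. When $N \geq 3$ and the homology is torsion-free, it is diffeomorphic to the projective space or to the quadric. As an application, a closed four-manifold carrying a positive definite connection with uniruled twistor space is homeomorphic to $S^4$ or $\C P^2$.

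\section*{Introduction}

A {\it symplectic Fano manifold} is a closed connected symplectic manifold $(X,\omega)$ whose first Chern class $c_1$ equals $[\omega]$ in real cohomology. In dimension four it is a del Pezzo surface, by work of Gromov, McDuff, Taubes and Ohta--Ono, see \cite{OO}. In dimension twelve there are examples with infinite fundamental group, which therefore are not Fano varieties, see \cite{Rez}, \cite{FP2}. Fine and Panov asked whether in dimension six such a manifold is always diffeomorphic to a Fano threefold, see \cite{FP1}, \cite{FP3}. The classification results that we know of assume a Hamiltonian circle action. Under that assumption, Tolman \cite{Tol} determined the cohomology ring and Chern classes when the Betti numbers are those of $\C P^3$, Lindsay and Panov \cite{LP} proved that $X$ is simply connected and of Todd genus one, and Cho \cite{Cho} treated semifree actions. This article replaces the action by a hypothesis on rational curves and has three aims. The first is a numerical form of Mori's classification of extremal rays (Theorem \ref{theoext}), the second is to list the possible quantum products (Theorem \ref{theoquant}), and the third is to recover the topology of $X$ from them (Theorems \ref{theochern}, \ref{theodiff} and \ref{theotwist}).

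Let $X$ be a symplectic Fano manifold of dimension six. Its {\it minimal Chern number} $N$ is the non-negative generator of the group $c_1(\pi_2(X))$. We assume throughout that $N \geq 2$. Denote by $p \in H^6(X;\Z)$ the class of a point and by $\star$ the small quantum product. Our hypothesis on curves reads
\begin{equation}
\label{hyp}
p \star p \neq 0 .
\end{equation}
It means that some genus zero Gromov--Witten invariant $\langle p,p,x\rangle_\beta$ does not vanish. This is a form of symplectic rational connectedness in the sense of \cite{LR}, \cite{Tian}. Proposition \ref{propbig} compares it with the version where more insertions are allowed. The Fano threefolds with $N \geq 2$ form ten families, see \cite{IP}. Five of them have $N=2$ and $b_2=1$. The others are
\begin{equation}
\label{list}
\C P^3, \qquad Q^3, \qquad (\C P^1)^3, \qquad F, \qquad B,
\end{equation}
where $Q^3$ is the quadric, $F$ the manifold of complete flags of $\C^3$ and $B$ the blow-up of $\C P^3$ at a point.

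The algebraic classification rests on the contraction of extremal rays \cite{Mori} and on vanishing theorems. Neither tool is available for symplectic six-manifolds. Ruan \cite{Ruan} showed that extremal rays of projective threefolds can be detected by counting spheres. We go in the opposite direction, and read the structure of a ray from the associativity of the quantum product. Associativity cannot be enough, since it is unaffected when the cubic form of $X$ is multiplied by a constant. In particular it says nothing about the volume $c_1^3$. This is where curves of higher genus enter. The products that we find are semisimple, so that they determine the invariants of all genera by Teleman's theorem \cite{Tel}. Among these, the contributions of constant maps of genus one and two are characteristic numbers, and the second one is sensitive to the unknown constant.

The first part of the article describes the classes that deform the product with $H^2(X;\Q)$. In the second part we prove that (\ref{hyp}) implies $b_2(N-1) \leq 3$ and that, unless $(N,b_2)=(2,1)$, the quantum product is up to scale that of one of the manifolds (\ref{list}) or of a sixth, fictitious, model. In the third part we rule out the sixth model and fix the scale. The manifold is then simply connected, with the rational cohomology ring and the Chern classes of one of the manifolds (\ref{list}). If its homology is torsion-free, it is diffeomorphic to that manifold as soon as $N \geq 3$, or as soon as some count of spheres through two or three points equals $\pm 1$. We end with the twistor spaces of positive definite connections, which were at the origin of the question.

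These results do not answer the question of Fine and Panov in full. We assume the existence of a non-zero invariant and do not prove it. We do not classify the manifolds with $N=1$, nor those with $N=2$ and $b_2=1$.

\tableofcontents

\section{Extremal classes}

\subsection{Statement of the results}

Put $V=H^2(X;\Q)$ and identify $H^4(X;\Q)$ and $H_2(X;\Q)$ with its dual $V^*$. Thus $ab \in V^*$ and $abc \in \Q$ for $a,b,c \in V$. The cubic form $a \mapsto a^3$ is not zero, since $c_1^3>0$. We call it {\it non-degenerate} when no $a \neq 0$ satisfies $aV=0$, or equivalently when the products $ab$ span $V^*$. We write $H=\frac12 c_1$, we let $\Lambda \subset V^*$ be the image of $H_2(X;\Z)$, and we denote by $\beta^\perp \subset V$ the kernel of $\beta \in \Lambda$.

For $\beta \in \Lambda \setminus \{0\}$, let $\langle x_1,\dots,x_k\rangle_\beta$ be the genus zero Gromov--Witten invariant, summed over the integral classes with image $\beta$, see \cite{MS}. It vanishes unless $\sum(\frac12\deg x_i-1)=\beta(c_1)$ and this Chern number is a positive multiple of $N$. For a given Chern number, only finitely many classes contribute. We single out the following invariants, where $\gamma,\gamma' \in V^*$:
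$$
\begin{array}{lll}
n_\beta=\langle p\rangle_\beta, \quad M_\beta(\gamma,\gamma')=\langle \gamma,\gamma'\rangle_\beta & \text{ when } & \beta(c_1)=2,\\[2pt]
u_\beta \in V, \quad \gamma(u_\beta)=\langle p,\gamma\rangle_\beta & \text{ when } & \beta(c_1)=3,\\[2pt]
P_\beta=\langle p,p\rangle_\beta & \text{ when } & \beta(c_1)=4.
\end{array}
$$
The symmetric form $M_\beta$ is also viewed as a linear map $V^* \to V$. We say that $\beta$ is {\it active} when one of these invariants is non-zero.

\begin{theo}
\label{theoext}
Let $X$ be a symplectic Fano manifold of dimension six with $N \geq 2$ and $b_2 \geq 2$, and let $\beta$ be an active class.

1) If $\beta(c_1)=2$, then $\beta$ is of exactly one of the following types.
\begin{itemize}
\item {\rm Conic type.} Here $n_\beta \neq 0$, and $zz'=\sigma(z,z')\beta$ for $z,z' \in \beta^\perp$, where $\sigma$ is a non-degenerate form on $\beta^\perp$. The form $M_\beta$ is determined by $M_\beta(\beta)=0$ and $M_\beta(zH)=n_\beta z$ for $z \in \beta^\perp$.
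\item {\rm Quadric type.} Here $n_\beta \neq 0$, $b_2=2$, and a generator $z$ of $\beta^\perp$ satisfies $z^2=0$.
\item {\rm Plane type.} Here $n_\beta=0$, and every $E$ in the image of $M_\beta$ satisfies $E\beta^\perp=0$.
\end{itemize}
In the first two cases, the cubic form is non-degenerate and divisible by $\beta$. In the third case, if the cubic form is non-degenerate, then $M_\beta=m\,E\otimes E$ and $Eab=t\,\beta(a)\beta(b)$ for all $a,b \in V$, with $m,t \neq 0$.

2) If $\beta(c_1)=3$, then $b_2=2$, the class $u_\beta$ generates $\beta^\perp$ and $u_\beta^2=0$.

3) If $\beta(c_1)=4$, then $\beta=\beta'+\beta''$, where $\beta'$ and $\beta''$ are active of Chern number two and $n_{\beta'} \neq 0$.
\end{theo}

\begin{rem}
On a projective threefold with $b_2 \geq 2$, an extremal ray of length at least two defines a $\C P^1$-bundle, a quadric fibration, the blow-up of a smooth point or a $\C P^2$-bundle \cite{Mori}. Parts 1) and 2) give the shapes of the corresponding cubic forms, in that order. Part 3) plays the role of bend and break.
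\end{rem}

\subsection{Proof of Theorem \ref{theoext}}

We use the relations (\ref{rel2}), (\ref{rel3}) and (\ref{rel4}), established in the formulary of \S \ref{subsectform}. Parts 2) and 3) follow at once from (\ref{rel3}) and (\ref{rel4}), since $\beta^\perp \neq 0$. Assume then that $\beta(c_1)=2$, so that $\beta(H)=1$, and omit the index $\beta$. Relation (\ref{rel2}) gives
$$M(zz')=0 \quad \text{and} \quad M(zH)=nz \qquad \text{for all } z,z' \in \beta^\perp.$$

Suppose first that $n \neq 0$. The map $z \mapsto zH$ is then injective on $\beta^\perp$. Moreover $n\,zz'z''=M(zH,z'z'')=0$ for $z,z',z'' \in \beta^\perp$. Hence $\beta$ divides the cubic form, and $zz'=\sigma(z,z')\beta$ with $\sigma(z,z')=Hzz'$. An element $z$ lies in the radical of $\sigma$ exactly when $zH \in \Q\beta$.

If $\sigma \neq 0$, the relation $M(zz')=0$ gives $M(\beta)=0$. An element $z$ of the radical then satisfies $nz=M(zH)=0$. Thus $\sigma$ is non-degenerate, $V^*=\Q\beta \oplus \beta^\perp H$, and $\beta$ is of conic type. If $\sigma=0$, then $\beta^\perp$ injects into $\Q\beta$, so that $b_2=2$ and $\beta$ is of quadric type. In both cases, let $a$ satisfy $aV=0$. If $a \notin \beta^\perp$, the cubic form vanishes on $V=\Q a\oplus\beta^\perp$, which is absurd. So $a \in \beta^\perp$, and $aH=0$ forces $a=0$.

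Suppose now that $n=0$, and let $E=M(\gamma)$. By (\ref{rel2}), $Ezc=M(\gamma,zc)=0$ for all $z \in \beta^\perp$ and $c \in V$. Hence $E\beta^\perp=0$, and $Eab=t(E)\beta(a)\beta(b)$ for some linear form $t$ on the image of $M$. When the cubic form is non-degenerate, $t$ is injective, so that $M$ has rank one. $\square$

\subsection{Formulary}
\label{subsectform}

The small quantum product is defined on $H^*(X;\Q)\otimes\Q[\Lambda]$. It is associative, and commutative on the even part \cite{MS}. By the divisor axiom, a class $a \in V$ acts on the even part by
$$a \star x=ax+\sum_{\beta \neq 0}\beta(a)\,e^\beta\,\Phi_\beta(x), \qquad \text{where } \int_X\Phi_\beta(x)\,y=\langle x,y\rangle_\beta .$$
Since $N \geq 2$, the only non-zero components of the operators $\Phi_\beta$ are the following ones, for $c \in V$ and $\gamma \in V^*$:
$$
\begin{array}{llll}
\Phi_\beta(c)=n_\beta\,\beta(c)\cdot 1, & \Phi_\beta(\gamma)=M_\beta(\gamma), & \Phi_\beta(p)=n_\beta\,\beta & \text{ if } \beta(c_1)=2,\\[2pt]
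 & \Phi_\beta(\gamma)=\gamma(u_\beta)\cdot 1, & \Phi_\beta(p)=u_\beta & \text{ if } \beta(c_1)=3,\\[2pt]
 & & \Phi_\beta(p)=P_\beta\cdot 1 & \text{ if } \beta(c_1)=4.
\end{array}
$$

\begin{prop}
\label{proprel}
Let $\beta \in \Lambda$ and $a,b,c \in V$, and put $z=\beta(b)a-\beta(a)b$, which is an arbitrary element of $\beta^\perp$. Then
\begin{align}
& M_\beta(zc)=n_\beta\,\beta(c)\,z && \text{if } \beta(c_1)=2, \label{rel2}\\
& z\otimes u_\beta=u_\beta\otimes z \quad \text{and} \quad z\,u_\beta=0 && \text{if } \beta(c_1)=3, \label{rel3}\\
& P_\beta\,z=\sum_{\beta'+\beta''=\beta}\big(\beta'(a)\beta''(b)-\beta'(b)\beta''(a)\big)\,n_{\beta'}\,M_{\beta''}(\beta') && \text{if } \beta(c_1)=4, \label{rel4}
\end{align}
where $\beta'$ and $\beta''$ have Chern number two.
\end{prop}

{\bf Proof:}

The operators $a\star$ and $b\star$ commute. The coefficient of $e^\beta$ in their commutator gives
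$$[z,\Phi_\beta]+\sum_{\beta'+\beta''=\beta}\big(\beta'(a)\beta''(b)-\beta'(b)\beta''(a)\big)\,\Phi_{\beta'}\Phi_{\beta''}=0,$$
where $z$ acts by cup product. When $\beta(c_1) \leq 3$, the sum vanishes. We get (\ref{rel2}) by evaluating this identity on $c$, and (\ref{rel3}) by evaluating it on $V^*$ and on $p$. When $\beta(c_1)=4$ and $\gamma \in V^*$, we have $[z,\Phi_\beta](\gamma)=-P_\beta\,\gamma(z)$ and $\Phi_{\beta'}\Phi_{\beta''}(\gamma)=n_{\beta'}M_{\beta''}(\beta',\gamma)$. This gives (\ref{rel4}). $\square$

\begin{lemma}
\label{lemmavan}
The square $p\star p$ vanishes in each of the following cases.

(i) All the invariants $n_\beta$, $u_\beta$ and $P_\beta$ vanish.

(ii) The active classes do not span $V^*$.
\end{lemma}

{\bf Proof:}

In case (i), $a\star p=0$ for every $a \in V$. Moreover $H\star H=H^2$, and $H\star H^2$ differs from a non-zero multiple of $p$ by an element of $V\otimes\Q[\Lambda]$. Thus $p$ belongs to the ideal generated by $V$, and $p\star p=0$. In case (ii), some $z \neq 0$ is killed by all active classes, so that $z\star$ is the cup product with $z$. Choose $\gamma \in V^*$ with $z\gamma=p$. Then $p\star p=\gamma\star(z\star p)=0$. $\square$

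\section{Quantum products}

\subsection{Statement of the results}
\label{subsectmodels}

We call {\it models} the quantum cohomology algebras of the five manifolds (\ref{list}), together with a sixth algebra $W$. Let $x_1,x_2,x_3$ be the standard generators of $H^2((\C P^1)^3)$. Identify the Novikov variables of the last two factors. Then $W$ is the subalgebra fixed by the exchange of these two factors, with the restricted pairing and the same class $c_1$.

Three of the models have $b_2=2$. In each of them $c_1=2(x+y)$ for a basis $(x,y)$ of $H^2$. For $F$ it consists of the pull-backs of the hyperplane class under the two projections onto $\C P^2$. For $B$, the class $x$ is the pull-back of the hyperplane class and $y=x-E$, where $E$ is the exceptional divisor. For $W$, we take $x=x_1$ and $y=x_2+x_3$. The active classes of Chern number two form the dual basis $(\beta',\beta'')$. The class $\beta'$ is of conic type with $n_{\beta'}=1$, and the remaining data are as follows.
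$$
\begin{array}{c|cccc|l}
 & x^3 & x^2y & xy^2 & y^3 & \text{the class } \beta''\\
\hline
F & 0 & 1 & 1 & 0 & \text{conic type, } n_{\beta''}=1\\
B & 1 & 1 & 1 & 0 & \text{plane type, } M_{\beta''}=E\otimes E\\
W & 0 & 0 & 2 & 0 & \text{quadric type, } n_{\beta''}=2
\end{array}
$$

All six models are semisimple for generic values of the Novikov variables. This is well known for $\C P^3$, $Q^3$ and $(\C P^1)^3$, and follows for the subalgebra $W$. Put $q'=e^{\beta'}$ and $q''=e^{\beta''}$. In the quantum algebra of $F$ we have $y^3=q''(x+y)$ and $x^2-xy+y^2=q'+q''$. In that of $B$ we have $y^3=q''(x-y)$ and $x(x-y)=q'$. These two algebras are thus generated by $y$, which satisfies the generically separable equations $(y^2-q'')^3=q'q''^2$ and $y^6+q''y^4=q'q''^2$ respectively.

\begin{defi}
\label{defimodel}
Let $A_0$ be a model and $\Lambda_0$ its lattice of curve classes. We say that $X$ is modelled on $A_0$ with scale $s \in \Q^*$ when there exist an isomorphism $\varphi : A_0 \to H^{ev}(X;\Q)$ of graded rings for the cup products and a homomorphism $\nu : \Lambda_0 \to \Q^*$ such that:
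\begin{itemize}
\item $\varphi(c_1)=c_1$, $\int_X\varphi(\cdot)=s\int(\cdot)$, and the identification of the spaces $H_2$ induced by $\varphi|_{H^2}$ maps $\Lambda_0$ into $\Lambda$;
\item $\varphi$ preserves the quantum products once $e^\beta$ is sent to $\nu(\beta)e^\beta$.
\end{itemize}
\end{defi}

\begin{theo}
\label{theoquant}
Let $X$ be a symplectic Fano manifold of dimension six with $N \geq 2$ and $(N,b_2) \neq (2,1)$. Then either $X$ satisfies one of the conditions (i), (ii) of Lemma \ref{lemmavan}, or it is modelled on one of the six models. The model is $\C P^3$ when $N=4$, it is $Q^3$ when $N=3$, and it is one of $(\C P^1)^3$, $F$, $B$, $W$ when $N=2$. When $N \geq 5$, condition (i) holds.
\end{theo}

\begin{cor}
\label{cormukai}
A symplectic Fano manifold of dimension six with $N \geq 2$ and $p\star p \neq 0$ satisfies $b_2(N-1) \leq 3$. $\square$
\end{cor}

\begin{rem}
When $b_2=1$ the relations of Proposition \ref{proprel} are empty. For $N \geq 3$ there is a single invariant, which the homomorphism $\nu$ absorbs. For $N=2$ there are three, and this is why that case escapes us. The quantum cohomology of Fano threefolds with $b_2=1$ and $b_3=0$ is studied from the point of view of associativity in \cite{BM}.
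\end{rem}

\begin{prop}
\label{propbig}
Assume that $N \geq 2$ and that the cubic form is non-degenerate. Consider the genus zero invariants of non-zero classes, with any number of insertions of even degree. Under condition (i), those with one insertion $p$ vanish. Under condition (ii), those with two insertions $p$ vanish.
\end{prop}

A semisimple algebra has no non-zero nilpotent element. So, for a manifold as in Theorem \ref{theoquant} with non-degenerate cubic form, hypothesis (\ref{hyp}) holds as soon as some invariant $\langle p,p,x_1,\dots,x_k\rangle_\beta$ with even insertions is non-zero. The proof of Proposition \ref{propbig} is the reconstruction argument of Kontsevich and Manin \cite{KM}. McDuff used it in the same way for one insertion $p$ in the appendix of \cite{McD}.

\subsection{Proofs of Theorem \ref{theoquant} and Proposition \ref{propbig}}

{\bf Proof of Theorem \ref{theoquant}:}

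Assume that neither (i) nor (ii) holds. In particular $N \leq 4$.

If $N=4$, some $P_\beta$ is non-zero, and part 3) of Theorem \ref{theoext} forces $b_2=1$. Put $a=\frac14c_1$ and $s=a^3$. The only quantum correction to the operator $a\star$ is $a\star p=P_\beta e^\beta$. Thus $X$ is modelled on $\C P^3$, with $\nu(\beta)=sP_\beta$.

If $N=3$ and $b_2 \geq 2$, part 2) of Theorem \ref{theoext} gives $b_2=2$. Since (ii) fails, it also gives a basis of $V$ made of two classes of square zero, so that the cubic form vanishes. Hence $b_2=1$. Put $a=\frac13c_1$, $s=\frac12a^3$ and $u_\beta=ta$. The only corrections to $a\star$ are the terms $2st\,e^\beta$ in $a\star a^2$ and $ta\,e^\beta$ in $a\star p$. Thus $X$ is modelled on $Q^3$, with $\nu(\beta)=st$.

Suppose from now on that $N=2$ and $b_2 \geq 2$. Let $T$ be the set of active classes of Chern number two. Its elements are pairwise non-proportional. By part 3) of Theorem \ref{theoext}, $T$ spans $V^*$ and contains a class with $n_\beta \neq 0$. The cubic form is therefore non-degenerate, and the even quantum algebra is generated by $V$. By (\ref{rel4}), this algebra is determined by the cubic form and by the pairs $(n_\beta,M_\beta)$, $\beta \in T$. The models obey Proposition \ref{proprel} as well, and so do their transports by any $\varphi$ and $\nu$. It is thus enough to match the cubic form, the set $T$ and these pairs with those of a transported model.

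Let $\beta' \in T$ be of conic type and $\beta'' \in T$ be of plane type, with $Eab=t\,\beta''(a)\beta''(b)$. The restriction of this form to $\beta'^\perp$ has rank one. It also equals $\beta'(E)\sigma$, where $\sigma$ is non-degenerate. Hence
\begin{equation}
\label{conicplane}
b_2=2 \quad \text{and} \quad \beta'(E) \neq 0 .
\end{equation}

Consider first the case $b_2 \geq 3$. There is no class of quadric type, and by (\ref{conicplane}) there is none of plane type. The elements of $T$ are thus of conic type. They divide the cubic form and span $V^*$. It follows that $b_2=3$, that $T$ is a basis $(\beta_1,\beta_2,\beta_3)$ and that $a^3=6s\,\beta_1(a)\beta_2(a)\beta_3(a)$ for some $s \neq 0$. As $M_{\beta_i}$ is determined by $n_{\beta_i}$, the manifold is modelled on $(\C P^1)^3$, with $\nu(\beta_i)=n_{\beta_i}$.

There remains the case $b_2=2$. The cubic form is a binary cubic, which is not a cube since it is non-degenerate. A class of conic type is a simple factor of it, and a class of quadric type is a double factor. The square of a class of plane type belongs to the two-dimensional space of polar forms $a \mapsto Ea^2$.

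If the cubic is of the form $\ell^2\ell'$, every polar form is divisible by $\ell$. Then $T$ consists of a multiple of $\ell$ and of a multiple of $\ell'$, and the latter is of conic type. If the cubic has no multiple factor, $T$ contains a class of conic type and none of quadric type. It contains at most two classes of plane type, because the squares of three pairwise non-proportional linear forms are linearly independent. Suppose that it contains one, say $\beta$, and let $z$ generate $\beta^\perp$. Then $E \notin \beta^\perp$, for otherwise $E^2=0$ and the cubic would have a double factor. As $Ez=0$, the cubic is a sum of two cubes in the basis $(E,z)$, and has only one real linear factor. To sum up, $T$ always contains a class of conic type, and either it has two elements, or it consists of three classes of conic type, or of one class of conic type and two of plane type.

In particular, distinct pairs of distinct elements of $T$ have distinct sums. Let $\beta',\beta'' \in T$ be distinct, with $\beta'$ of conic type. Put $\beta=\beta'+\beta''$, and let $(x,y)$ be the basis dual to $(\beta',\beta'')$, so that $H=x+y$. Then $y^3=0$, the number $k=xy^2$ is non-zero, and $M_{\beta'}=\frac1k n_{\beta'}\,y\otimes y$. Apply the linear form $\beta$ to (\ref{rel4}), with $a=x$ and $b=y$. We find $n_{\beta'}M_{\beta''}(\beta',\beta)=n_{\beta''}M_{\beta'}(\beta'',\beta)$, that is
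\begin{equation}
\label{compat}
M_{\beta''}(\beta',\beta)=\frac{n_{\beta''}}{k}.
\end{equation}
We examine this equation for each type of $\beta''$.

a) {\it Conic type.} Then $x^3=0$ and $M_{\beta''}=n_{\beta''}\,x\otimes x/(x^2y)$. Equation (\ref{compat}) gives $x^2y=k$. The cubic form is $k$ times that of $F$, and its third linear factor is $\beta'+\beta''$.

b) {\it Plane type.} Equation (\ref{compat}) reads $\beta'(E)\beta(E)=0$, so that $\beta(E)=0$ by (\ref{conicplane}). We may take $E=x-y$. The relation $Ex=0$ gives $x^3=x^2y=k$. The cubic form is $k$ times that of $B$.

c) {\it Quadric type.} Then $x^2=0$ and $xH=k\beta''$. The cubic form is $\frac k2$ times that of $W$. Relation (\ref{rel2}) gives $M_{\beta''}(\beta'')=\frac1k n_{\beta''}x$, and (\ref{compat}) then gives $M_{\beta''}(\beta',\beta')=0$. So $M_{\beta''}$ is determined by $n_{\beta''}$.

We can now exclude the sets $T$ with three elements. If all three were of conic type, each would be the midpoint of the two others by a), which is impossible. Suppose that $\beta_0$ is of conic type and that $\beta_1,\beta_2$ are of plane type, with associated classes $E_1,E_2$. From $E_1E_2=t_1\beta_1(E_2)\beta_1=t_2\beta_2(E_1)\beta_2$ we get $\beta_2(E_1)=\beta_1(E_2)=0$. By b), the form $\beta_0+\beta_1$ also vanishes on $E_1$, so that $\beta_0+\beta_1=2\beta_2$. Likewise $\beta_0+\beta_2=2\beta_1$. Hence $\beta_1=\beta_2$, a contradiction.

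Thus $T=\{\beta',\beta''\}$. In each of the cases a), b), c), the pairs $(n_{\beta'},M_{\beta'})$ and $(n_{\beta''},M_{\beta''})$ are each determined up to a non-zero factor, which we absorb into $\nu$. The manifold is modelled on $F$, $B$ or $W$ respectively. $\square$\\

{\bf Proof of Proposition \ref{propbig}:}

Consider the WDVV equation in class $\beta$ for four even classes $x_1,\dots,x_4$ and a list $S$ of further even insertions, see \cite{KM}. When the terms in which $\beta$ splits into two non-zero classes vanish, it reduces to
\begin{equation}
\label{linear}
\langle x_1x_2,x_3,x_4,S\rangle_\beta+\langle x_1,x_2,x_3x_4,S\rangle_\beta=\langle x_1x_3,x_2,x_4,S\rangle_\beta+\langle x_1,x_3,x_2x_4,S\rangle_\beta .
\end{equation}
Below, $a,b \in V$ and $\gamma,\gamma' \in V^*$. Recall that the products $ab$ span $V^*$.

Assume (i), and argue by induction on $\beta(c_1)$. Then (\ref{linear}) holds whenever one insertion is $p$. The quadruples $(a,b,p,p)$ and $(a,\gamma,p,p)$ show that the invariants with two insertions $p$ and a third insertion of degree at least four vanish. Since $P_\beta=0$, all those with two insertions $p$ vanish. The quadruple $(a,b,\gamma,p)$ then gives $\langle ab,\gamma,p,S\rangle_\beta=0$. Since $n_\beta$ and $u_\beta$ vanish, the first statement follows.

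Assume (ii), and let $z \neq 0$ be killed by all active classes. We claim that all even invariants of the classes $\beta$ with $\beta(z) \neq 0$ vanish. In any splitting of such a class, one summand has the same property. So (\ref{linear}) holds, by induction on $\beta(c_1)$. As $\beta$ is not active, the preceding argument shows that its invariants with an insertion $p$ vanish. The quadruple $(a,b,\gamma,\gamma')$ then gives $\langle ab,\gamma,\gamma',S\rangle_\beta=0$, and the claim follows since $M_\beta=0$. By the divisor axiom, every even invariant of a non-zero class with an insertion $z$ is therefore zero. Hence (\ref{linear}) holds for the quadruple $(z,\gamma,p,c_1)$ in every class $\beta \neq 0$. Choosing $z\gamma=p$, we get $\beta(c_1)\langle p,p,S\rangle_\beta=0$. $\square$

\section{Chern numbers}

\subsection{Statement of the results}

\begin{theo}
\label{theochern}
Let $X$ be a symplectic Fano manifold of dimension six with $N \geq 2$, $(N,b_2) \neq (2,1)$ and $p\star p \neq 0$. Then $X$ is simply connected. Moreover, for one of the manifolds $X_0$ of the list (\ref{list}), there is an isomorphism of graded rings $H^*(X_0;\Q) \to H^*(X;\Q)$ which preserves the class of a point and the Chern classes. In particular $b_3=0$, $c_1c_2=24$, and $(N,b_2,c_1^3)$ is one of
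$$(4,1,64), \quad (3,1,54), \quad (2,3,48), \quad (2,2,48), \quad (2,2,56).$$
\end{theo}

\begin{theo}
\label{theodiff}
Under the hypotheses of Theorem \ref{theochern}, assume that $H_2(X;\Z)$ is torsion-free. When $N=2$, assume also that one of the invariants $\langle p,p\rangle_\beta$ or $\langle p,p,p\rangle_\beta$ equals $\pm1$. Then $X$ is diffeomorphic to $X_0$.
\end{theo}

\begin{rem}
Semisimplicity is already known to constrain topology. It forces the odd cohomology to vanish \cite{HMT}, and it determines the genus one potential \cite{DZ}, hence the class $c_2$ as a linear form on $V$. Neither fact sees the scale $s$ of Definition \ref{defimodel}. We fix it in genus two.
\end{rem}

\subsection{Cohomological field theories}

A {\it cohomological field theory} consists of a finite-dimensional complex vector space $A$, a non-degenerate symmetric form $\eta$, a unit $1 \in A$, and equivariant linear maps $\Omega_{g,n} : A^{\otimes n} \to H^*(\M_{g,n};\C)$ for $2g-2+n>0$. Pulling back by a gluing map amounts to contracting with $\eta^{-1}$. Inserting $1$ amounts to pulling back by the forgetful map $\pi$, and $\Omega_{0,3}(1,x,y)=\eta(x,y)$. The form $\Omega_{0,3}$ defines a product on $A$, and the theory is {\it semisimple} when this algebra is. Suppose that $A$ is graded, and let $c \in A$ have degree one. The theory is {\it homogeneous of dimension $\delta$} when
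\begin{equation}
\label{homog}
\deg\Omega_{g,n}(x_1,\dots,x_n)+\pi_*\Omega_{g,n+1}(x_1,\dots,x_n,c)=\Big((g-1)\delta+\sum_i|x_i|\Big)\,\Omega_{g,n}(x_1,\dots,x_n),
\end{equation}
where $\deg$ multiplies $H^{2j}$ by $j$. We use the following result of Teleman \cite{Tel}, in the form given in \cite{PPZ}.

\begin{theo}[Teleman]
\label{theotel}
A semisimple homogeneous theory given in genus zero extends uniquely to a homogeneous theory in all genera. The latter is determined by the algebra $A$, the form $\eta$, the grading, the element $c$ and the dimension $\delta$.
\end{theo}

Two operations preserve homogeneous theories. For $s \in \C^*$, the classes $s^{1-g}\Omega_{g,n}$ form a theory with the same product and with the form $s\eta$. The tensor product of two theories, defined by the cup product of their classes, is homogeneous for $c=c'\otimes1+1\otimes c''$ and $\delta=\delta'+\delta''$.

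The Gromov--Witten classes of a closed symplectic manifold satisfy the axioms of Kontsevich and Manin \cite{KM}, see \cite{RT} and \cite{FO}. Let $X$ be a symplectic Fano manifold of dimension six without odd rational cohomology, and let $\rho : \Lambda \to \C^*$ be a character. Sum the Gromov--Witten classes with the weights $\rho(\beta)$. These sums are finite, by the dimension axiom and Gromov compactness. They define a theory $\Omega^X$ on $H^*(X;\C)$, homogeneous of dimension three for the complex grading and $c=c_1$.

\begin{lemma}
\label{lemmaconst}
For every $a \in V$,
$$\int_{\M_{1,1}}\Omega^X_{1,1}(a)=-\frac{c_2\,a}{24} \qquad \text{and} \qquad \int_{\M_{2}}\Omega^X_{2,0}=\frac{c_3-c_1c_2}{5760}.$$
If $c_1$ takes even values on $\Lambda$, then $\int_{\M_{1,1}}\Omega^X_{1,1}(\gamma)=0$ for every $\gamma \in H^4(X;\C)$.
\end{lemma}

{\bf Proof:}

In every genus, the space of stable maps of class $\beta$ with $n$ marked points has complex virtual dimension $\beta(c_1)+n$. The last integral thus involves classes with $\beta(c_1)=1$, and there are none. The first two involve classes with $\beta(c_1)=0$, hence only constant maps. These contribute the Euler class of $\mathbb{E}^*\otimes TX$ over $\M_{g,n}\times X$, where $\mathbb{E}$ is the Hodge bundle. With $\lambda_1=c_1(\mathbb{E})$, the results are $-c_2\,a\int_{\M_{1,1}}\lambda_1$ and $\frac12(c_3-c_1c_2)\int_{\M_2}\lambda_1^3$. These two integrals equal $\frac1{24}$ and $\frac1{2880}$, see \cite{GP}. $\square$

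\subsection{Proofs of Theorems \ref{theochern} and \ref{theodiff}}

{\bf Proof of Theorem \ref{theochern}:}

Suppose to begin with that $X$ is simply connected. By Lemma \ref{lemmavan} and Theorem \ref{theoquant}, it is modelled on one of the six models, with some data $\varphi$, $s$, $\nu$. Every character of $\Lambda_0$ extends to $\Lambda$. We may therefore choose $\rho$ so that the model is semisimple for the weights $\nu\rho$. The even quantum algebra of $X$ is then semisimple for the weights $\rho$.

It follows as in \cite{HMT} that $X$ has no odd rational cohomology. Indeed, if two odd classes satisfied $\int_X\alpha\alpha' \neq 0$, then $\alpha\star\alpha'$ would be a non-zero even element of square zero. Thus $\Omega^X$ is a semisimple homogeneous theory, and $c_3=2+2b_2$.

Assume that the model is one of the manifolds $X_0$ of the list (\ref{list}). By Theorem \ref{theotel}, $\varphi^*\Omega^X_{g,n}=s^{1-g}\,\Omega^{X_0}_{g,n}$, where $\Omega^{X_0}$ is formed with the weights $\nu\rho$. In genus one, Lemma \ref{lemmaconst} gives
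$$c_2(X)\,\varphi(a)=c_2(X_0)\,a \quad \text{for all } a \in H^2(X_0;\Q).$$
In particular $c_1c_2=24$ on $X$. The two manifolds have the same Euler number $c_3 \leq 8$. In genus two, the same lemma gives
$$c_3-24=s^{-1}(c_3-24).$$
Hence $s=1$, and $\varphi$ preserves the class of a point and all Chern classes.

We must next exclude the model $W$. Keep the basis $(x,y)$ of \S \ref{subsectmodels}, and put $k=\int_X xy^2=2s$. The quantum algebra of $X$ is the tensor product of that of $\C P^1$, with basis $(1,x)$, and of a three-dimensional algebra $A$. The latter is the part of the quantum algebra of $\C P^1\times\C P^1$, with equal Novikov variables, which is fixed by the exchange of the factors. Its form $\eta$ is $s$ times the intersection form. It has a graded basis $(1,y,w)$ with $\eta(1,w)=1$ and $\eta(y,y)=k$.

The genus zero theory of $\C P^1\times\C P^1$ restricts to $A$, because a class with exactly one anti-invariant insertion, the others being invariant, vanishes. After rescaling by $s$, Theorem \ref{theotel} extends this restriction to a theory $\Omega^A$, homogeneous of dimension two with $c=2y$. By the uniqueness in the same theorem,
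$$\Omega^X=\Omega^{\C P^1}\otimes\Omega^A .$$
For degree reasons, only constant maps contribute to the following three classes of $\C P^1$:
$$\Omega^{\C P^1}_{1,1}(1)=2, \qquad \Omega^{\C P^1}_{1,1}(x)=-\lambda_1, \qquad \Omega^{\C P^1}_{2,0}=-2\lambda_1 .$$
The degree zero part of $\Omega^A_{1,1}(1)$ is $\dim A=3$. Put $\theta=\int_{\M_{1,1}}\Omega^A_{1,1}(y)$. Since $X$ is simply connected and $N=2$, the class $H$ is integral. Lemma \ref{lemmaconst}, applied to $x$, $y$ and $w$, gives
$$c_2\,x=3, \qquad c_2\,y=-48\,\theta, \qquad \int_{\M_{1,1}}\Omega^A_{1,1}(w)=0 .$$
Thus $c_1c_2=6-96\,\theta$. Since $c_3=6$, the genus two integral of Lemma \ref{lemmaconst} equals $\theta/60$.

We compute this integral a second time, as $-2\int_{\M_2}\lambda_1\Omega^A_{2,0}$. Mumford's relation \cite{Mum} reads $10\lambda_1=\delta_0+2\delta_1$, where $\delta_0$ and $\delta_1$ are one half of the push-forwards of $\M_{1,2}$ and $\M_{1,1}\times\M_{1,1}$. Given dual bases $(e_i)$ and $(e^i)$ of $A$, we obtain
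$$\int_{\M_2}\lambda_1\Omega^A_{2,0}=\frac1{20}\sum_i\int_{\M_{1,2}}\Omega^A_{1,2}(e_i,e^i)+\frac1{10}\sum_i\int_{\M_{1,1}}\Omega^A_{1,1}(e_i)\int_{\M_{1,1}}\Omega^A_{1,1}(e^i).$$
The first sum vanishes. Indeed $\Omega^A_{1,2}(1,w)$ is pulled back from $\M_{1,1}$, and integrating (\ref{homog}) for $g=n=1$ and $x_1=y$ gives $\int_{\M_{1,2}}\Omega^A_{1,2}(y,y)=0$. The second sum equals $\theta^2/k$. Comparing the two computations,
$$\frac{\theta}{60}=-\frac{\theta^2}{5k},$$
so that $\theta=0$ or $\theta=-k/12$. As $H^3=3k$, we get $c_1c_2=6$ in the first case and $3\,c_1c_2=18+8H^3$ in the second. Now $H^3$ is an integer, and $c_1c_2$ is divisible by $24$ because the Todd genus of a closed almost complex manifold is an integer. Both cases are impossible. This proves the theorem when $X$ is simply connected.

Let finally $X$ be arbitrary, with universal cover $\widetilde X$. The domain of a stable map of genus zero is simply connected. Evaluation at two marked points therefore lifts to the covering $(\widetilde X\times\widetilde X)/\pi_1(X)$ of $X\times X$. If $\pi_1(X)$ were infinite, this covering would be a connected non-compact manifold of dimension twelve. The pull-back of $p\times p$ to it would vanish, contradicting (\ref{hyp}). So $\pi_1(X)$ has finite order $m$.

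The manifold $\widetilde X$ is then symplectic Fano, with the same minimal Chern number and with $b_2(\widetilde X) \geq b_2(X)$. Each stable map of genus zero has $m$ lifts. Hence $m\langle p,p,x\rangle_\beta$ is the sum, over the classes lying above $\beta$, of the invariants of $\widetilde X$ with the pulled-back insertions. It follows that $\widetilde X$ satisfies (\ref{hyp}), and by the first part of the proof its Todd genus is one. This is $m$ times the Todd genus of $X$, so that $m=1$. $\square$\\

{\bf Proof of Theorem \ref{theodiff}:}

By the theorem of Wall \cite{Wall} and Jupp \cite{Jupp}, a closed oriented simply connected smooth six-manifold with torsion-free homology is determined up to diffeomorphism by $b_3$ and by the lattice $H^2(X;\Z)$, equipped with the cubic form and the classes $w_2$ and $p_1$. Here $w_2$ is the reduction of $c_1$ and $p_1=c_1^2-2c_2$. In view of Theorem \ref{theochern}, it is enough to prove that the inclusion $\Lambda_0 \subset \Lambda$ is an equality. When $N \geq 3$, both lattices have rank one and are generated by a class of Chern number $N$.

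Let $N=2$. The set $T$ of active classes of Chern number two is a basis of $\Lambda_0$. For $\beta \in T$, the number $\nu(\beta)$ equals $n_\beta$ in the conic case and $M_\beta(\beta,\beta)$ in the plane case. It is an integer, since the genus zero invariants of a symplectic Fano manifold with integral insertions are integers \cite{MS}. The basis of $H^2(X_0;\Z)$ dual to $T$ consists of pull-backs of ample classes under non-constant morphisms. A curve of $X_0$ through two general points thus has positive coordinates in the basis $T$. By hypothesis, $\nu(\beta)$ times an integer equals $\pm1$ for the class $\beta$ of such a curve. Hence $\nu=\pm1$ on $T$.

The classes $M_{\beta}(\beta')$, for distinct $\beta,\beta' \in T$, belong to $H^2(X;\Z)$, and they now agree up to sign with those of $X_0$. The latter are $x_1,x_2,x_3$ for $(\C P^1)^3$, they are $x,y$ for $F$, and $y,E$ for $B$. In each case they generate $H^2(X_0;\Z)$. So $H^2(X_0;\Z) \subset H^2(X;\Z)$, and dually $\Lambda \subset \Lambda_0$. $\square$

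\subsection{Twistor spaces of definite connections}

Let $\xi$ be an $SO(3)$-bundle over a closed connected four-manifold $Y$. A connection on $\xi$ is {\it definite} when its curvature is non-zero on every tangent two-plane. We recall the following facts from \cite{FP1}. Such a connection orients $Y$, identifies $\xi$ with the bundle of self-dual forms of a conformal structure, and has a sign. The unit sphere bundle $Z$ of $\xi$, called the {\it twistor space}, carries a symplectic form for which the antipodal map $\tau$ of the fibres is anti-symplectic. When the sign is positive, $Z$ is a symplectic Fano manifold up to scale, and $c_1=2H$, where $H$ is the Euler class of the vertical tangent bundle.

It is conjectured that only $S^4$ and $\C P^2$ carry positive definite connections \cite{FKP}. This is proved in \cite{FP3} for connections invariant under a circle action. We call $Z$ {\it uniruled} when some invariant $\langle p,x_1,\dots,x_k\rangle_\beta$, with $\beta \neq 0$ and with insertions of even degree, is non-zero.

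\begin{theo}
\label{theotwist}
Let $Y$ be a closed connected four-manifold with a positive definite connection. If its twistor space is uniruled, then $Y$ is homeomorphic to $S^4$ or $\C P^2$.
\end{theo}

{\bf Proof:}

Here $V=\Q H\oplus H^2(Y;\Q)$, and $H^2$ is the pull-back of $p_1(\xi)$. Put $r=\int_Y p_1(\xi)$. The cubic form is
$$(tH+\alpha)^3=2t\,(rt^2+3\alpha^2).$$
Since $H^3 \neq 0$, we have $r \neq 0$. The quadratic factor is thus non-degenerate, and so is the cubic form. The class $f$ of a fibre has Chern number four, so that $N \in \{2,4\}$. As $w_2(\xi)=w_2(Y)$ lifts to an integral class, $Z$ is the projectivization of a complex vector bundle of rank two. Hence $f$ is primitive in $\Lambda$. In particular $N=4$ when $b_2(Z)=1$, and Theorem \ref{theoquant} applies to $Z$ in all cases.

By Proposition \ref{propbig}, condition (i) of Lemma \ref{lemmavan} fails. If $b_2(Z)=1$, condition (ii) then fails too. If $b_2(Z) \geq 2$, Theorem \ref{theoext} provides a class $\beta$ of Chern number two with $n_\beta \neq 0$, which divides the cubic form. It is not proportional to $f$, since $f$ is primitive. So it divides the non-degenerate form $rt^2+3\alpha^2$, which forces $b_2(Z)=2$. Since $\tau$ is anti-symplectic, the class $-\tau_*\beta$ is active as well. It agrees with $\beta$ on $H$ and is opposite to it on $H^2(Y;\Q)$, where $\beta$ does not vanish. These two classes span $V^*$, and condition (ii) fails again.

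Thus $Z$ is modelled on a generically semisimple algebra, and $p\star p \neq 0$. By Theorem \ref{theochern}, $Z$ is simply connected. Hence $Y$ is a smooth simply connected four-manifold with $b_2(Y) \leq 1$, and the result follows from Freedman's classification \cite{Fre}. $\square$

\end{document}
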